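\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\setlist[enumerate]{label=(\alph*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\operatorname}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\comass}{comass}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Homological norms and short geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

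\begin{abstract}
We bound the harmonic norm of a cohomology class by the Gromov norm of its
Poincar\'e dual. For pinched negatively curved $3$-manifolds we find the
optimal dependence on the injectivity radius, for every pinching constant.
The hyperbolic case proves a conjecture of Brock and Dunfield. In higher
dimensions we lower the exponent obtained by Connell and Wang, and we remove
the injectivity radius from their inequality for irreducible locally
symmetric manifolds, apart from finitely many pairs of a symmetric space and
a degree.
\end{abstract}

\maketitle

\section{Introduction and Results}

Let $M=\Gamma\backslash X$ be a closed, connected, oriented Riemannian
manifold of dimension $n\geq3$, with universal cover $X$. Its real homology
carries a topological seminorm \cite{Gromov}, and its real cohomology carries
a norm which depends on the metric.

\begin{defn}
For $\alpha\in H_k(M,\R)$, the Gromov norm $\norm{\alpha}_1$ is the infimum
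of $\sum|a_i|$ over the singular cycles $\sum a_i\sigma_i$ representing
$\alpha$. For $\beta\in H^p(M,\R)$, the harmonic norm $\norm{\beta}_H$ is the
$L^2$-norm of the harmonic form representing $\beta$.
\end{defn}

We write $\beta^*$ for the Poincar\'e dual of $\beta\in H^p(M,\R)$.
Throughout, $0\leq p\leq n-2$ and
\[
k=n-p,\qquad q=k-1,\qquad I=\min\{\Inj(M),\tfrac12\}.
\]
Building on work of Bergeron, \c{S}eng\"un and Venkatesh \cite{BSV}, Brock
and Dunfield compared the two norms in dimension three. (They use the
Thurston norm, which is $\frac12\norm{\beta^*}_1$ by \cite{Gabai}.)

\begin{theorem}[Theorems 1.2 and 1.4 of \cite{BD}]\label{thm:BD}
If $M$ is a hyperbolic $3$-manifold and $\beta\in H^1(M,\R)$, then
\[
\frac{\pi}{2\sqrt{\vol(M)}}\norm{\beta^*}_1\leq\norm{\beta}_H\leq
\frac{5\pi}{\sqrt{\Inj(M)}}\norm{\beta^*}_1 .
\]
There are examples with $I\to0$ in which $\norm{\beta}_H/\norm{\beta^*}_1$
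grows like $\sqrt{\log(1/I)}$.
\end{theorem}

They conjectured that this logarithmic growth is the worst possible. Han
\cite[Theorem 1.1]{Han} confirmed this for manifolds of bounded volume, with
a constant depending on the volume bound.

Connell and Wang \cite{CW} carried both inequalities to higher dimensions.
The right-hand inequality, which is our subject, needs the following
hypotheses. Here $\op{srk}(X)$ is the largest dimension of a totally geodesic
submanifold of the form $Y\times\R$, and $\Ric_{l+1}<0$ means that
$\sum_{i=1}^lK(v,e_i)<0$ for all orthonormal $v,e_1,\dots,e_l$.

\begin{defn}\label{def:adm}
The pair $(M,p)$ is admissible if one of the following holds.
\begin{enumerate}
\item The sectional curvatures satisfy $-b^2\leq K\leq-1$, where $b\geq1$.
\item $X$ is a symmetric space of noncompact type and rank at least two,
$k\geq\op{srk}(X)+2$, and $X$ has no factor among $\HH^2$,
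$\op{SL}(3,\R)/\op{SO}(3)$, $\op{SL}(4,\R)/\op{SO}(4)$,
$\op{Sp}(2,\R)/\op{U}(2)$, $G_2^2/\op{SO}(4)$.
\item $M$ is nonpositively curved of geometric rank one, and $\Ric_{l+1}<0$
for some $l\geq1$ with $4l\leq k$.
\end{enumerate}
\end{defn}

\begin{theorem}[Theorem 1.6 of \cite{CW}]\label{thm:CW}
If $(M,p)$ is admissible, then
$\norm{\beta}_H\leq C\,I^{-s/2}\norm{\beta^*}_1$, where $s$ equals $1$,
$\op{rank}(X)$ and $l$ in the three respective cases. The constant depends
only on $n,b$ in case (a), and only on $X$ otherwise.
\end{theorem}

Our main result improves case (a) in every dimension and degree.

\begin{theorem}\label{thm:main}
If $-b^2\leq K\leq-1$, then every $\beta\in H^p(M,\R)$ satisfies
\[
\norm{\beta}_H\leq C(n,b)\,\Phi\,\norm{\beta^*}_1,\qquad\text{where}\quad
\Phi=\begin{cases}
1& pb<q,\\
\sqrt{\log(1/I)}& pb=q,\\
I^{-\frac{pb-q}{2(pb+q)}}& pb>q.
\end{cases}
\]
\end{theorem}

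The case $n=3$, $p=q=b=1$ is the conjecture of Brock and Dunfield.

\begin{corollary}\label{cor:BD}
There is a universal constant $C$ such that, for every closed oriented
hyperbolic $3$-manifold $M$ and every $\beta\in H^1(M,\R)$,
\[
\norm{\beta}_H\leq C\sqrt{\log(1/I)}\,\norm{\beta^*}_1 .
\]
\end{corollary}

The corollary is sharp by Theorem \ref{thm:BD}. In dimension three, Theorem
\ref{thm:main} is also sharp for every other value of $b$. In higher
dimensions, no exponent below $\frac12$ works for all $b$.

\begin{theorem}\label{thm:sharp}
Let $n\geq3$ and $b>1$. There are $c>0$, closed oriented $n$-manifolds $M_j$
with $-b^2\leq K\leq-1$ and $\Inj(M_j)\to0$, and nonzero classes
$\beta_j\in H^1(M_j,\R)$ such that
\[
\norm{\beta_j}_H\geq c\,\Inj(M_j)^{-\theta}\norm{\beta_j^*}_1,
\qquad\text{where}\quad
\theta=\begin{cases}\frac{b-1}{2(b+1)}&n=3,\\[2pt]
\frac12-\frac{4n^2}{b}&n\geq4.\end{cases}
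\]
\end{theorem}

When the universal cover is fixed, the injectivity radius can almost always
be removed. We call $M$ irreducible if no finite cover of it is a Riemannian
product. This is automatic in cases (a) and (c).

\begin{theorem}\label{thm:uniform}
Let $(M,p)$ be admissible with $M$ irreducible. Then
\[
\norm{\beta}_H\leq C(X)\norm{\beta^*}_1\qquad\text{for all }\beta\in H^p(M,\R),
\]
except possibly when $M$ is non-arithmetic and $(X,k)$ is, up to scale, one
of the nine pairs below. For these pairs the inequality holds with the
indicated extra factor.
\[
\begin{array}{l|l}
(\HH^3,2),\ (\HH^4,2),\ (\HH^7,3),\ (\CH^3,3)&\sqrt{\log(1/I)}\\
(\HH^6,2),\ (\HH^7,2),\ (\CH^3,2)&\log(1/I)\\
(\HH^5,2),\ (\CH^2,2)&I^{-1/6}
\end{array}
\]
If $M$ is arithmetic with trace field of degree $d_\Gamma$, then $C(X)$ may
be replaced by $C(X)e^{-c(X)d_\Gamma}$ with $c(X)>0$.
\end{theorem}

For instance, the bound is uniform over all closed hyperbolic manifolds of a
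given dimension $n\geq8$, although these have arbitrarily short geodesics
\cite{BT}. The arithmetic case does not assume Lehmer's conjecture.

Finally, when the injectivity radius is large we obtain exponential decay in
every admissible degree.

\begin{theorem}\label{thm:large}
If $(M,p)$ is admissible and $\Inj(M)\geq1$, then
\[
\norm{\beta}_H\leq C\,e^{-h\Inj(M)/2}\norm{\beta^*}_1
\qquad\text{for all }\beta\in H^p(M,\R).
\]
In case (a), $h=n-1-p$ and $C=C(n,b)$. Otherwise $h>0$ and $C$ depend only on
$X$.
\end{theorem}

\begin{remark}
In case (a), \cite[Theorem 1.9]{CW} gives the rate $h=n-1-2pb$ when this
number is positive. For hyperbolic $3$-manifolds, Theorem \ref{thm:large}
replaces the factor $\Inj(M)^{-1/2}$ of \cite{BD,CW} by $e^{-\Inj(M)/2}$.
\end{remark}

\begin{remark}
We do not determine the optimal exponent in Theorem \ref{thm:main} when
$n\geq4$ and $pb>q$. Among the nine pairs, we know the extra factor to be
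necessary only for $(\HH^3,2)$. For reducible manifolds of small injectivity
radius we do not improve Theorem \ref{thm:CW}.
\end{remark}

The proofs in \cite{BD,CW} bound a harmonic form pointwise, and Han
\cite{Han} showed that the pointwise analogue of Corollary \ref{cor:BD}
fails. In Section \ref{sec:comass} we instead replace the harmonic form by a
cohomologous form which vanishes deep inside the Margulis tubes. The
estimate along the radial flow is of the kind used by Pansu \cite{Pansu} for
$L^p$-cohomology. In Section \ref{sec:lower} we deduce Theorem
\ref{thm:main}, and then prove Theorems \ref{thm:large} and
\ref{thm:uniform} with a monotonicity inequality for cycles of least mass.
Such inequalities are classical (see \cite{Anderson}), and Belolipetsky
\cite{Bel} used the area growth of minimal surfaces to bound the Thurston
norm from below. Section \ref{sec:examples} contains the examples of Theorem
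\ref{thm:sharp}.

\subsection*{Dictionary of notations}
Balls are taken in $X$, and forms and measures on $M$ are identified with
their lifts. The positive constants $C,c$ may change from line to line, and
$A\asymp A'$ means $cA\leq A'\leq CA$. Our comass is at least the usual one,
and is equivalent to it up to a dimensional constant.

\begin{center}
\begin{tabular}{|c|l|}
\hline
$|\phi|$ & pointwise Euclidean norm of a form $\phi$\\ \hline
$\comass(\varphi)$ & infimum of $\sup|\phi|$ over smooth forms $\phi$ in the
class $\varphi$\\ \hline
$\omega$, $\eta$ & harmonic forms of degrees $p$ and $k$\\ \hline
$\eps$, $\rho$ & a Margulis constant, and $\eps/100$\\ \hline
$Z$, $\ell$ & a maximal cyclic subgroup, and the length of its closed
geodesic\\ \hline
\end{tabular}
\end{center}

\section{Bounding the comass of a class by its harmonic norm}
\label{sec:comass}

\subsection{Local estimates}

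\begin{lemma}\label{lem:local}
Suppose $-b^2\leq K\leq0$ and $0<s\leq1$. There is $C=C(n,b,s)$ such that
\begin{enumerate}
\item $|\eta(x)|^2\leq C\int_{B(x,s)}|\eta|^2$ for every harmonic form $\eta$
on $M$ and every $x\in X$;
\item $\comass([\phi])\leq C\sup_{x\in X}\norm{\phi}_{L^2(B(x,s))}$ for every
smooth closed form $\phi$ on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the mean value inequality, which follows from the Bochner formula
and Moser iteration; see \cite[Lemma 2.2 and Theorem 2.4]{CW}.

For (b), the form $e^{-\Delta}\phi$ is cohomologous to $\phi$. The curvature
term in the Bochner formula is bounded in terms of $n$ and $b$. Semigroup
domination \cite{HSU} therefore gives
$|e^{-\Delta}\phi|\leq Ce^{-\Delta}|\phi|$, with the scalar Laplacian on the
right. The scalar heat kernel of $X$ is at most the Euclidean one \cite{DGM},
so
\[
|e^{-\Delta}\phi|(x)\leq C\int_Xe^{-d(x,y)^2/4}|\phi(y)|\,dy .
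\]
Cover $X$ by the $s$-balls centered on a maximal $s$-separated set. At most
$Ce^{Ct}$ centers lie within distance $t$ of $x$. Applying the
Cauchy--Schwarz inequality on each ball and summing proves (b).
\end{proof}

\subsection{Cutting off in the thin part}
For the rest of this section $-b^2\leq K\leq-1$, constants depend only on $n$
and $b$, and $\eta$ is a harmonic $k$-form with $\norm{\eta}_{L^2(M)}=1$.

By the Margulis lemma \cite{BGS} there is $\eps=\eps(n,b)\in(0,1)$ such that
the elements of $\Gamma$ moving a given point less than $\eps$ generate a
cyclic group. Put $\rho=\eps/100$. Each maximal cyclic subgroup $Z<\Gamma$ is
the stabilizer of a geodesic, its axis. Let $r$ be the distance to the axis,
let $\ell$ be the translation length of a generator, and set
\[
\delta_Z(x)=\min_{1\neq\gamma\in Z}d(x,\gamma x),\qquad
U_Z=\{\delta_Z\leq\tfrac35\eps\},\qquad
W_Z=\{\tfrac15\eps\leq\delta_Z\leq\tfrac35\eps\}.
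\]
The function $\delta_Z$ is $2$-Lipschitz. The sets $\{\delta_Z<\eps\}$ are
pairwise disjoint, and $Z\backslash\{\delta_Z<\eps\}$ is relatively compact
in $Z\backslash X$ and embeds in $M$. We only consider those $Z$ with
$U_Z\neq\emptyset$, so that $I\leq\ell<1$.

Define
\[
N(y)=\#\{\gamma\in Z:d(y,\gamma y)\leq2\rho\},\qquad
E(s)=\int_{Z\backslash\{\delta_Z<\eps,\ |r-s|<\rho\}}|\eta|^2 .
\]
Then $N\leq 2/\ell$, $E\leq1$ and $\int_\R E\leq2\rho$. For $y\in U_Z$, the
ball $B(y,\rho)$ lies in $\{\delta_Z<\eps\}$ and maps to $Z\backslash X$ with
multiplicity at most $N(y)$. By Lemma \ref{lem:local}(a),
\begin{equation}\label{eq:point}
|\eta(y)|^2\leq C\,N(y)E(r(y))\leq C/\ell\qquad(y\in U_Z).
\end{equation}

The homotopy $\exp(v)\mapsto\exp(sv)$, for $v$ normal to the axis and
$0\leq s\leq1$, is smooth and $Z$-equivariant. Since $k\geq2$, the form
$\eta$ restricts to zero on the axis. The homotopy formula thus gives a
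smooth $Z$-invariant $q$-form $\xi_Z$ on $X$ with $d\xi_Z=\eta$. If $F_t$
denotes the flow of $-\nabla r$, then off the axis
\[
\xi_Z(x)=\int_0^{r(x)}\bigl(F_t^*\iota_{\nabla r}\eta\bigr)(x)\,dt .
\]
Displacement functions of elements of $Z$ are convex and minimal on the axis.
Hence $\delta_Z$ does not increase along the flow, and flow lines starting in
$U_Z$ stay in $U_Z$.

\begin{lemma}\label{lem:cut}
We have $\comass([\eta])\leq C\bigl(1+\sup\norm{\xi_Z}_{L^2(B)}\bigr)$, where
the supremum is over all $Z$ and all $\rho$-balls $B\subset W_Z$.
\end{lemma}

\begin{proof}
By smoothing a Lipschitz function of $\delta_Z$, we obtain a smooth
$Z$-invariant function $\chi_Z:X\to[0,1]$ with $|d\chi_Z|\leq C$, equal to
$1$ on $\{\delta_Z\leq\eps/4\}$ and to $0$ on $\{\delta_Z\geq\eps/2\}$. Do
this for one $Z$ in each conjugacy class and translate by $\Gamma$. Then
\[
\eta-\sum_Zd(\chi_Z\xi_Z)=\Bigl(1-\sum_Z\chi_Z\Bigr)\eta
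-\sum_Zd\chi_Z\wedge\xi_Z
\]
descends to a form on $M$ cohomologous to $\eta$.

Let $B$ be any $\rho$-ball. If the first term on the right is not identically
zero on $B$, then every $\delta_Z$ exceeds $\eps/5$ on $B$. In that case $B$
embeds in $M$, so this term has $L^2(B)$-norm at most $1$. If $d\chi_Z$ is
not identically zero on $B$, then $B\subset W_Z$, which happens for at most
one $Z$. Now apply Lemma \ref{lem:local}(b).
\end{proof}

On $(\nabla r)^\perp$, the Hessian comparison theorem gives
$\tanh r\leq\nabla^2r\leq b\coth(br)$. At a point with $r>t$, the $n-1=p+q$
singular values of $dF_t$ on $(\nabla r)^\perp$ therefore lie between
\[
\frac{\sinh b(r-t)}{\sinh br}\qquad\text{and}\qquad
\frac{\cosh(r-t)}{\cosh r}\leq\min\{1,2e^{-t}\}.
\]
Let $P_t$ be the product of the $q$ largest of them. It is nonincreasing in
$t$, and
\begin{equation}\label{eq:xi}
|\xi_Z(x)|\leq\int_0^{r(x)}P_t(x)\,|\eta(F_tx)|\,dt,\qquad P_t\leq Ce^{-qt}.
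\end{equation}
Let $J_t$ be the product of all of them, which is the Jacobian of $F_t$.
Where $r\geq t+1$, each singular value is at least $\frac12e^{-bt}$, so
\begin{equation}\label{eq:jac}
P_t^2\leq Ce^{(pb-q)t}J_t\qquad\text{on }\{r\geq t+1\}.
\end{equation}

\subsection{Pinched negative curvature}

\begin{theorem}\label{thm:comass}
With $\Phi$ as in Theorem \ref{thm:main}, we have
$\comass([\eta])\leq C\Phi$.
\end{theorem}

\begin{proof}
Let $B\subset W_Z$ be a $\rho$-ball, and note that it embeds in
$Z\backslash X$. By Lemma \ref{lem:cut} it suffices to show
$\norm{\xi_Z}_{L^2(B)}\leq C\Phi$. The lower curvature bound gives
\begin{equation}\label{eq:core}
\vol(Z\backslash\{r\leq3\})\leq C\ell .
\end{equation}
If $B$ meets $\{r\leq2\}$, this forces $\ell\geq c$, and then
$|\xi_Z|\leq C$ on $B$ by \eqref{eq:point} and \eqref{eq:xi}. So we assume
$r>2$ on $B$.

We first deal with the last unit of each flow line, where \eqref{eq:jac} is
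not available. For $x\in B$, \eqref{eq:point} and the monotonicity of $P_t$
give
\[
\int_{r(x)-1}^{r(x)}P_t(x)|\eta(F_tx)|\,dt\leq
C\ell^{-1/2}\int_{r(x)-2}^{r(x)-1}P_t(x)\,dt .
\]
Put $g=|\eta|+\ell^{-1/2}\mathbf 1_{\{r\leq2\}}$ and
$B_t=B\cap\{r\geq t+1\}$. Then \eqref{eq:xi} and Minkowski's inequality yield
\[
\norm{\xi_Z}_{L^2(B)}\leq C\int_0^\infty A(t)\,dt,\qquad\text{where}\quad
A(t)^2=\int_{B_t}P_t^2\,(g\circ F_t)^2 .
\]

We bound $A(t)$ in two ways. Since $g\leq CI^{-1/2}$ on $U_Z$, we have
$A(t)\leq CI^{-1/2}e^{-qt}$. Next, $F_t$ is a $Z$-equivariant diffeomorphism
from $\{r>t\}$ onto $\{r>0\}$, so $F_t(B_t)$ embeds in $Z\backslash U_Z$. Let
$r_0$ be the value of $r$ at the center of $B$. By \eqref{eq:jac}, a change
of variables and \eqref{eq:core},
\[
A(t)^2\leq Ce^{(pb-q)t}\int_{F_t(B_t)}g^2\leq
Ce^{(pb-q)t}\bigl(E+\mathbf 1_{[0,3]}\bigr)(r_0-t).
\]
The last factor has bounded integral in $t$.

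Fix $T\geq0$. We use the second bound and the Cauchy--Schwarz inequality on
$[0,T]$, and the first bound on $[T,\infty)$:
\[
\norm{\xi_Z}_{L^2(B)}\leq C\Bigl(\int_0^Te^{(pb-q)t}dt\Bigr)^{1/2}
+CI^{-1/2}e^{-qT}.
\]
If $pb<q$, let $T\to\infty$. Otherwise take $T=\log(1/I)/(pb+q)$. In each
case both terms are at most $C\Phi$.
\end{proof}

\subsection{Real and complex hyperbolic manifolds}
Now let $X$ be $\HH^n$, or $\CH^m$ with $n=2m$ and $-4\leq K\leq-1$. We
assume that $\Gamma$ lies in the identity component $G$ of $\op{Isom}(X)$.
Set
\[
(\nu,\sigma)=\begin{cases}
\bigl(\lfloor\frac{n+1}2\rfloor,\ \frac12\max\{0,|n-2k|-1\}\bigr)&X=\HH^n,\\
\bigl(m+1,\ |m-k|\bigr)&X=\CH^m.
\end{cases}
\]
By work of Donnelly and of Pedon, the Hodge Laplacian on square integrable
$k$-forms on $X$ is at least $\sigma^2$; see \cite[Section 2]{CP}. For
$y\in X$, let $D(y)$ be the distance from $y$ to $\{\delta_Z\geq\eps/5\}$.

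\begin{lemma}\label{lem:count}
We have $N(y)\leq Ce^{\nu D(y)}$.
\end{lemma}

\begin{proof}
After conjugating $\Gamma$, we may take $y$ to be a fixed base point. Give
the Lie algebra $\mathfrak g$ the inner product defined by the Cartan
involution at $y$. Fix a small ball $\Omega\subset\mathfrak g$ about $0$ on
which $\exp$ is injective and $\op{ad}Y$ is the power series logarithm of
$\Ad(\exp Y)$. Let $L=\{Y\in\Omega:\exp Y\in Z\}$. The compact set
$\{g\in G:d(y,gy)\leq2\rho\}$ has a fixed finite cover by sets $O$ with
$O^{-1}O\subset\exp\Omega$. Hence $N(y)\leq C\#L$.

The elements of $Z$ are semisimple and commute, so the same holds for the
elements of $L$. The span $\mathfrak h$ of $L$ therefore has dimension at
most the rank of $\mathfrak g\otimes\mathbb C$. This rank is
$\lfloor\frac{n+1}2\rfloor$ in the real case and $m$ in the complex case.

Let $g$ be the transvection of length $D=D(y)$ taking $y$ to a nearest point
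of $\{\delta_Z\geq\eps/5\}$. For distinct $Y,Y'\in L$, the element
$\exp(Y-Y')\in Z$ is nontrivial, so $\exp(\Ad(g^{-1})(Y-Y'))$ moves $y$ by at
least $\eps/5$. Thus $\Ad(g^{-1})L$ is a $c$-separated subset of the
ellipsoid $\Ad(g^{-1})(\Omega\cap\mathfrak h)$. The singular values of
$\Ad(g^{-1})$ are at most $e^D$, apart from a single value $e^{2D}$ in the
complex case. Comparing volumes in $\Ad(g^{-1})\mathfrak h$ gives
$\#L\leq Ce^{\nu D}$.
\end{proof}

The next proof is the weighted estimate of Agmon, in the form used by Li and
Wang \cite{LW}.

\begin{lemma}\label{lem:decay}
For $y\in U_Z$ we have $|\eta(y)|^2\leq Ce^{(\nu-2\sigma)D(y)}$.
\end{lemma}

\begin{proof}
By \eqref{eq:point} and Lemma \ref{lem:count} we may assume $\sigma>0$ and
$D(y)\geq2$. Every compactly supported Lipschitz $k$-form $\phi$ on
$Z\backslash X$ satisfies
\[
\sigma^2\int|\phi|^2\leq\int|d\phi|^2+|d^*\phi|^2 .
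\]
To see this, lift $\phi$ to $X$, cut it off outside $j$ consecutive periods,
apply the spectral bound on $X$, divide by $j$ and let $j\to\infty$.

Take $s=D(y)-1$ and $\phi=w\eta$, where
$w=\min\{D,1\}e^{\sigma\min\{D,s\}}$. Since $\eta$ is closed and coclosed,
$|d\phi|^2+|d^*\phi|^2=|dw|^2|\eta|^2$. Almost everywhere, $dw=0$ on
$\{D=0\}\cup\{D\geq s\}$, $|dw|\leq C$ on $\{0<D<1\}$, and
$|dw|\leq\sigma w$ on $\{1\leq D<s\}$. It follows that
\[
\sigma^2e^{2\sigma s}\int_{Z\backslash\{D\geq s\}}|\eta|^2\leq
C\int_{Z\backslash\{0<D<1\}}|\eta|^2\leq C .
\]
As $B(y,\rho)\subset\{D\geq s\}$, Lemma \ref{lem:local}(a) gives
$|\eta(y)|^2\leq CN(y)e^{-2\sigma D(y)}$. Lemma \ref{lem:count} finishes the
proof.
\end{proof}

\begin{theorem}\label{thm:hyp}
If $(X,k)$ is not one of the nine pairs of Theorem \ref{thm:uniform}, then
$\comass([\eta])\leq C$. For those pairs, this holds with the extra factor
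listed there.
\end{theorem}

\begin{proof}
Put $\lambda=\nu-2\sigma-2q$. For $\HH^n$, the number $2\sigma+2q$ equals
$n-3$ if $2k<n$, equals $n-2$ if $2k=n$, and equals $4k-n-3$ if $2k>n$. For
$\CH^m$ it equals $2m-2$ if $k\leq m$, and is at least $2m+2$ otherwise.
Hence $\lambda<0$ except for the nine pairs. In the three rows of the table
we have, respectively,
\[
\lambda=\sigma=0;\qquad \lambda=0<\sigma;\qquad \lambda=q=1,\ \sigma=0 .
\]

By Lemma \ref{lem:cut} it suffices to bound $|\xi_Z(x)|$ for $x\in W_Z$. For
such $x$ we have $D(F_tx)\leq t$. By Lemma \ref{lem:decay}, the integrand in
\eqref{eq:xi} is at most $C\max\{e^{-qt},e^{\lambda t/2}\}$. This settles the
case $\lambda<0$.

The integrand is also at most $CI^{-1/2}e^{-qt}$, by \eqref{eq:point}. If
$\lambda=0$, splitting the integral at $T=\log(1/I)/(2q)$ gives
$|\xi_Z(x)|\leq C\log(1/I)$. This is the second row.

Finally, suppose $\sigma=0$. By \eqref{eq:point} and Lemma \ref{lem:count},
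the integrand is at most $Ce^{\lambda t/2}E(r(x)-t)^{1/2}$. Therefore, for
all $T\geq0$,
\[
|\xi_Z(x)|\leq C\Bigl(\int_0^Te^{\lambda t}dt\Bigr)^{1/2}+CI^{-1/2}e^{-qT}.
\]
The choice $T=\log(1/I)/(\lambda+2q)$ gives the first and third rows.
\end{proof}

\section{Producing lower bounds on the Gromov norm}\label{sec:lower}

\subsection{Straightening}
For an admissible pair, the singular $k$-simplices can be straightened so
that their volumes are at most a constant $V$. This is due to Gromov and
Thurston in case (a), to Lafont--Wang and Wang in case (b), and to
Connell--Wang in case (c). Integration over a straightened cycle gives the
following statement.

\begin{theorem}[Theorem 3.2 and the proof of Theorem 3.3 of \cite{CW}]
\label{thm:straight}
If $(M,p)$ is admissible, then for all $\varphi\in H^k(M,\R)$ and
$\alpha\in H_k(M,\R)$,
\[
|\langle\varphi,\alpha\rangle|\leq V\comass(\varphi)\norm{\alpha}_1 .
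\]
Here $V=\pi/(k-1)!$ in case (a), and $V$ depends only on $X$ otherwise.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\omega$ be the harmonic representative of $\beta$. Then $*\omega$ is a
harmonic $k$-form of $L^2$-norm $\norm{\beta}_H$. By Theorems
\ref{thm:straight} and \ref{thm:comass},
\begin{equation}\label{eq:pair}
\norm{\beta}_H^2=|\langle[*\omega],\beta^*\rangle|
\leq V\comass([*\omega])\norm{\beta^*}_1
\leq C\Phi\norm{\beta}_H\norm{\beta^*}_1 .
\end{equation}
Dividing by $\norm{\beta}_H$ gives the theorem.
\end{proof}

\subsection{Cycles of least mass}
Let $(M,p)$ be admissible, with $K\geq-b^2$. From here to the end of the
section, constants depend only on $n,b$ in case (a), and only on $X$
otherwise, unless we say differently.

\begin{lemma}\label{lem:h}
There is $h>0$ such that, at each point of each geodesic sphere in $X$, any
$q$ principal curvatures have sum at least $h$. In case (a) we may take
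$h=q$.
\end{lemma}

\begin{proof}
Case (a) is Hessian comparison. Otherwise, let $\kappa$ be the minimum of
$-\sum_{i=1}^qK(v,e_i)$ over orthonormal $v,e_1,\dots,e_q$. In case (c),
$\kappa>0$ because $q\geq l$. In case (b), the kernel of $R(\cdot,v)v$ is
tangent to the parallel set of the geodesic through $v$. It thus has
dimension at most $\op{srk}(X)<k$, and again $\kappa>0$.

Along a radial geodesic, the shape operator $S$ of the spheres satisfies
$S'+S^2=-R(\cdot,v)v$ and $0\leq S\leq b\coth(br)$. Its trace $y$ over a
parallel $q$-plane orthogonal to $v$ therefore satisfies
$(y\sinh br)'\geq\kappa\sinh br$. As $r\to0$ we have
$y\sinh br\to qb\geq\kappa/b$. Integrating gives $y\geq(\kappa/b)\coth br$,
so we may take $h=\kappa/b$.
\end{proof}

Let $\mathcal N(s)=\sup_{x\in X}\#\{\gamma\in\Gamma:d(x,\gamma x)<s\}$.

\begin{prop}\label{prop:mass}
For every $R\geq1$ and every $\beta\in H^p(M,\R)$,
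\[
\norm{\beta}_H^2\leq Ce^{-hR}\mathcal N(2R)\norm{\beta^*}_1^2 .
\]
\end{prop}

\begin{proof}
Consider the functional $\phi\mapsto\langle[\phi],\beta^*\rangle$ on smooth
closed $k$-forms with the supremum norm. By Theorem \ref{thm:straight}, its
norm $\mathfrak m$ is at most $V\norm{\beta^*}_1$. The Hahn--Banach and Riesz
theorems give a measure $\mu$ on $M$ of total mass $\mathfrak m$, and a
measurable field $\tau$ of unit $k$-vectors, such that
\[
\langle[\phi],\beta^*\rangle=\int_M\phi(\tau)\,d\mu\qquad
\text{for all closed }\phi .
\]
If $F$ is a diffeomorphism isotopic to the identity, we may replace $\phi$ by
$F^*\phi$ on the right. Hence $\mathfrak m\leq\int_M|dF(\tau)|\,d\mu$, with
equality for $F=\op{id}$. Differentiating along the gradient flow of
$u\in C^\infty(M)$ gives
\begin{equation}\label{eq:stationary}
\int\langle\nabla^2u\cdot\tau,\tau\rangle\,d\mu=0,
\end{equation}
where $\nabla^2u$ acts on $k$-vectors as a derivation. By summing over
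$\Gamma$, the same identity holds on $X$ for $u\in C_c^\infty(X)$. The
integrand is at least the sum of the $k$ smallest eigenvalues of $\nabla^2u$.

We claim that for all $x\in X$,
\begin{equation}\label{eq:mono}
\mu(B(x,1))\leq Ce^{-hR}\mu(B(x,R))\leq Ce^{-hR}\mathcal N(2R)\,\mathfrak m .
\end{equation}
The second inequality holds because $B(x,R)\to M$ has multiplicity at most
$\mathcal N(2R)$. The first is trivial for $R\leq3$. For $R>3$, choose a
smooth $\zeta\geq0$ with $|\zeta'|\leq C$ which equals $te^{ht}$ on $[0,1]$,
is nondecreasing on $[0,R-1]$, and vanishes on $[R,\infty)$. Put
\[
\psi(t)=\zeta(t)e^{-ht},\qquad u(y)=-\int_{d(x,y)}^\infty\psi(t)\,dt .
\]
On $B(x,1)$ we have $\nabla^2u\geq1$. Away from $x$, the eigenvalues of
$\nabla^2u$ are $\psi'$ and the products of $\psi$ with the principal
curvatures of the sphere about $x$, which are nonnegative. By Lemma
\ref{lem:h}, any $k$ eigenvalues have sum at least
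\[
\min\{\psi'+h\psi,\ h\psi\}\geq\min\{\zeta'e^{-ht},0\}.
\]
This lower bound is zero unless $R-1<t<R$, where it is at least $-Ce^{-hR}$.
So \eqref{eq:mono} follows from \eqref{eq:stationary}.

Let $\omega$ be the harmonic representative of $\beta$. By the
Cauchy--Schwarz inequality, Lemma \ref{lem:local}(a) and Fubini's theorem,
\[
\norm{\beta}_H^4=\Bigl(\int_M(*\omega)(\tau)\,d\mu\Bigr)^2
\leq\mathfrak m\int_M|\omega|^2d\mu
\leq C\mathfrak m\int_M|\omega(y)|^2\mu(B(y,1))\,dy .
\]
Inserting \eqref{eq:mono} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Take $R=\Inj(M)$ in Proposition \ref{prop:mass}, so that $\mathcal N(2R)=1$.
\end{proof}

\subsection{Removing the injectivity radius}
We need two facts about arithmetic lattices. The first is the arithmetic
Margulis lemma of Fr\c{a}czyk, Hurtado and Raimbault \cite{FHR}. The second
is a standard weak consequence of Dobrowolski's bound on Mahler measures
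\cite{Dob}; see \cite{GV}.

\begin{theorem}\label{thm:arith}
Let $X$ be a symmetric space of noncompact type. There is $\eps_X>0$ such
that the following hold for every torsion-free, cocompact, irreducible
arithmetic lattice $\Gamma<\op{Isom}(X)^0$.
\begin{enumerate}
\item For each $x\in X$, the elements of $\Gamma$ with
$d(x,\gamma x)\leq\eps_Xd_\Gamma$ generate a virtually nilpotent group.
\item $\Inj(\Gamma\backslash X)\geq\eps_X/d_\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
In this proof all constants depend on $X$. Suppose first that $X$ is not
symmetric. Then we are in case (a) or (c), so $X$ is not a product. By
Eberlein \cite{Eberlein}, a nonsymmetric irreducible Hadamard manifold with a
compact quotient has discrete isometry group. This group acts properly and
cocompactly and contains $\Gamma$, so $\mathcal N(2)\leq C$. Proposition
\ref{prop:mass} with $R=1$ gives the result.

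Now let $X$ be symmetric. Pulling back to a cover of degree $j$ multiplies
$\norm{\beta}_H$ by $\sqrt j$, multiplies $\norm{\beta^*}_1$ by at most $j$,
and does not decrease $I$. We may therefore assume $\Gamma<\op{Isom}(X)^0$.
If $\Gamma$ is non-arithmetic, then $X$ is a real or complex hyperbolic space
\cite{Margulis,Corlette,GS}. In this case we use Theorem \ref{thm:hyp} in
place of Theorem \ref{thm:comass} in \eqref{eq:pair}.

Suppose $\Gamma$ is arithmetic. If $\eps_Xd_\Gamma<2$, then $\Inj(M)\geq c$
by Theorem \ref{thm:arith}(b). So $\mathcal N(2)\leq C$, and we conclude as
in the nonsymmetric case.

Otherwise put $R=\eps_Xd_\Gamma/2\geq1$. Given $x\in X$, the elements moving
$x$ less than $2R$ generate a virtually nilpotent group. By the solvable
subgroup and flat torus theorems \cite[Chapter II.7]{BH}, this group is
virtually abelian and preserves a flat. Projection to the flat does not
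increase displacements, and orbits in the flat are $2\Inj(M)$-separated.
Comparing Euclidean volumes gives
\[
\mathcal N(2R)\leq\bigl(1+2R/\Inj(M)\bigr)^n\leq(1+d_\Gamma^2)^n .
\]
By Proposition \ref{prop:mass},
\[
\norm{\beta}_H\leq C(1+d_\Gamma^2)^{n/2}e^{-h\eps_Xd_\Gamma/4}
\norm{\beta^*}_1\leq Ce^{-cd_\Gamma}\norm{\beta^*}_1 .\qedhere
\]
\end{proof}

\section{Producing classes of large harmonic norm}\label{sec:examples}

We now prove Theorem \ref{thm:sharp}. The examples contain tubes whose core
direction shrinks at rate $b$, while the other directions shrink at rate $1$.
The interpolation of warping functions follows the Gromov--Thurston
$2\pi$-theorem (see \cite{BlH}). Fix $a\in(1,b)$. Constants in this section
are independent of the parameters $R$, $R'$ and $j$.

\subsection{A model tube}
Given $R$ and $R'$, let $(v_1,v_2)$ be one of the two pairs of functions
\[
(a,a)\qquad\text{or}\qquad
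\bigl(a\coth a(r-R+R'),\ a\tanh a(r-R+R')\bigr).
\]
These are the logarithmic derivatives of the warping functions of a cusp and
of a tube in curvature $-a^2$.

\begin{lemma}\label{lem:tube}
For all large $R$ and $R'$ there is a smooth metric
\[
dr^2+f_1(r)^2g_{S^{n-2}}+f_2(r)^2dz^2,\qquad0\leq r\leq R,\quad z\in\R,
\]
with $-b^2\leq K\leq-1$ and the following properties.
\begin{enumerate}
\item $f_1=\sinh r$ and $f_2=\cosh br$ on $[0,1]$, and $f_i'/f_i=v_i$ on
$[R-1,R]$.
\item $f_1(R)\asymp e^R$ and $f_2(R)\asymp e^{bR}$, and $f_1(R)$ depends
continuously on $R$.
\item Suppose $M$ contains the quotient of this tube by a screw motion of
translation length $\ell$. If $\beta\in H^1(M,\Z)$ is nonzero on the core,
then $\norm{\beta}_H\geq c\,\ell^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_1=\coth r$ and $w_2=b\tanh br$. Fix a large $T$. Let $\chi$ be a
smooth nondecreasing function of $r-R$ with $\chi'\leq2/T$, equal to $0$ for
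$r\leq R-T-1$ and to $1$ for $r\geq R-1$. Define $f_i$ by its values on
$[0,1]$ and by
\[
f_i'/f_i=u_i=w_i+\chi\,(v_i-w_i).
\]
Then (a) and (b) hold. The sectional curvatures are convex combinations of
the negatives of
\[
u_1'+u_1^2,\qquad u_2'+u_2^2,\qquad u_1u_2,\qquad u_1^2-f_1^{-2}.
\]
For $r\leq R-T-1$ these equal $1$, $b^2$, $b\tanh(br)\coth r$ and $1$, all of
which lie in $[1,b^2]$.

On $[R-T-1,R]$, the functions $(w_1,w_2,v_1,v_2)$ tend to $(1,b,a,a)$ in
$C^1$ as $R,R'\to\infty$. For large $R,R'$ we thus have
$\coth r\leq u_1\leq b$, $1\leq u_2\leq b$ and $f_1\geq\sinh r$ there. So the
last two quantities lie in $[1,b^2]$. For the first two, write
\[
u_i'+u_i^2=(w_i'+w_i^2)+\chi'(v_i-w_i)
+\chi\bigl[(v_i-w_i)'+(v_i-w_i)(u_i+w_i)\bigr].
\]
The last two terms are nonnegative for $i=1$ and nonpositive for $i=2$. Hence
$u_1'+u_1^2\geq1$ and $u_2'+u_2^2\leq b^2$. In the other direction,
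\[
u_1'+u_1^2\leq a^2+2b/T+o(1)<b^2,\qquad
u_2'+u_2^2\geq a^2-2b/T-o(1)>1,
\]
provided $T$ was chosen large enough.

For (c), fix a rotation invariant $(n-1)$-form of integral $1$ with compact
support in the disk $\{r<1,\ z=0\}$. Pull it back to the tube and extend it
by zero. This gives a closed form $\phi$ on $M$ which is Poincar\'e dual to
the core, up to sign, and has $\norm{\phi}_{L^2}^2\leq C\ell$. The harmonic
representative $\omega$ of $\beta$ then satisfies
$1\leq|\int_M\omega\wedge\phi|\leq C\ell^{1/2}\norm{\beta}_H$.
\end{proof}

\subsection{Dimension three}
As in \cite{BD}, we use Dehn fillings of a manifold with two cusps.

\begin{proof}[Proof of Theorem \ref{thm:sharp} for $n=3$]
Take a hyperbolic two-component link in $S^3$ with linking number $L\neq0$,
such as $6^2_2$. Give its complement curvature $-a^2$, and truncate the cusps
along flat tori $T_1,T_2$ to obtain a compact manifold $Y$. Let
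$\mathsf m_i,\mathsf l_i$ be the meridians and longitudes. For large $j$
prime to $L$, define $\varphi_j\in H^1(Y,\Z)$ by $\varphi_j(\mathsf m_1)=j$
and $\varphi_j(\mathsf m_2)=1$. Its restrictions to $T_1$ and $T_2$ are
nonzero. Their kernels are generated by the slopes
$L\mathsf m_1-j\mathsf l_1$ and $Lj\mathsf m_2-\mathsf l_2$, both of length
$\asymp j$.

We fill these slopes using Lemma \ref{lem:tube} with $(v_1,v_2)=(a,a)$. For
each $T_i$, choose $R$ so that $2\pi f_1(R)$ is the length of the slope. Then
choose the screw motion so that the boundary of the quotient tube is
isometric to $T_i$, with the slope as meridian. Its translation length
satisfies $2\pi f_1(R)f_2(R)\ell=\op{area}(T_i)$. Hence $e^R\asymp j$ and
$\ell\asymp j^{-1-b}$. We obtain a smooth closed manifold $M_j$ with
$-b^2\leq K\leq-1$.

The metric on the $1$-neighborhood of $Y$ does not depend on $j$, so closed
geodesics meeting $Y$ have length at least $c$. Any other closed geodesic
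lies in a tube and covers its core. Thus $\Inj(M_j)\asymp j^{-1-b}$.

The class $\varphi_j$ extends uniquely to $\beta_j\in H^1(M_j,\Z)$, which is
nonzero on the cores. By Lemma \ref{lem:tube}(c),
$\norm{\beta_j}_H\geq cj^{(1+b)/2}$. By the triangle inequality, the Thurston
norm \cite{Thurston} of $\varphi_j$ on $Y$ is at most $Cj$. The boundary
curves of a norm minimizing surface bound disks in the filling tubes, and
capping them off gives $\norm{\beta_j^*}_1\leq Cj$. Therefore
\[
\frac{\norm{\beta_j}_H}{\norm{\beta_j^*}_1}\geq cj^{(b-1)/2}
\asymp\Inj(M_j)^{-\frac{b-1}{2(b+1)}} .\qedhere
\]
\end{proof}

\subsection{Higher dimensions}
Here we start from the construction of short geodesics by Agol \cite{Agol}
and Belolipetsky--Thomson \cite{BT}, which we repeat with explicit
parameters.

\begin{proof}[Proof of Theorem \ref{thm:sharp} for $n\geq4$]
Let $Q=-\sqrt2x_0^2+x_1^2+\dots+x_n^2$, with bilinear form $(\cdot,\cdot)$.
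Let $\Gamma_j$ be the principal congruence subgroup of level $10j^2$ in the
cocompact lattice $\op{SO}^0(Q,\Z[\sqrt2])$. It is torsion-free. Put
$e_0=(0,1,0,\dots,0)$ and $e_1=(1,j,0,\dots,0)$. The distance $d_j$ between
the hyperplanes $e_0^\perp,e_1^\perp\subset\HH^n$ satisfies
$\cosh d_j=j/(j^2-\sqrt2)^{1/2}$, so $d_j\asymp1/j$.

For $\gamma\in\Gamma_j$, the number $(\gamma e_i,e_{i'})-(e_i,e_{i'})$ lies
in $10j^2\Z[\sqrt2]$. Its Galois conjugate has absolute value at most $4j^2$,
because the conjugate of $Q$ is positive definite. So the number is either
zero or at least $25j^2$ in absolute value. In the second case, the
hyperplanes $\gamma e_i^\perp$ and $e_{i'}^\perp$ are at distance at least
$\op{arccosh}24$. In the first case they are at distance $d_j$ if $i\neq i'$,
and $\gamma e_i=e_i$ if $i=i'$, since $Q$ is anisotropic over
$\mathbb Q(\sqrt2)$.

The two hyperplanes therefore project to disjoint, embedded, two-sided closed
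hypersurfaces $\Sigma_0,\Sigma_1$ in $\Gamma_j\backslash\HH^n$, and distinct
lifts of these are at least $d_j$ apart. Moreover $\Sigma_0$ covers a fixed
orbifold with degree at most $(100j^4)^{n^2}$.

Cut along $\Sigma_0\cup\Sigma_1$, and double the component containing the
common perpendicular of length $d_j$. This gives a closed oriented hyperbolic
manifold $M_j$. Each closed geodesic in it either crosses the doubling locus
or comes from $\Gamma_j\backslash\HH^n$, so it has length at least $c/j$. The
perpendicular doubles to a closed geodesic of length $2d_j$ with trivial
holonomy, which crosses a copy of $\Sigma_0$ exactly once. Let $\beta_j$ be
dual to that copy. Since the simplicial volume of $\Sigma_0$ is proportional
to its volume, $\norm{\beta_j^*}_1\leq Cj^{4n^2}$.

Rescale to curvature $-a^2$. By the Margulis lemma and the triviality of the
holonomy, the short geodesic has an embedded tube of radius $R'$ with
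$e^{aR'}\asymp j$. We replace this tube by the model of Lemma \ref{lem:tube},
with the second choice of $(v_1,v_2)$ and with $z\in\R/\ell\Z$. Here $R$ and
$\ell$ are chosen so that
\[
f_1(R)=a^{-1}\sinh aR',\qquad \ell f_2(R)=2a^{-1}d_j\cosh aR' .
\]
The old and new metrics then agree on the outer unit collar of the tube. We
have $e^R\asymp j$ and $\ell\asymp j^{-b}$.

In the new metric, a closed geodesic of length less than $1$ either covers
the core or is a geodesic of the old metric. Thus $\Inj(M_j)\asymp j^{-b}$.
The Gromov norm has not changed, so Lemma \ref{lem:tube}(c) gives
\[
\frac{\norm{\beta_j}_H}{\norm{\beta_j^*}_1}\geq cj^{\,b/2-4n^2}
\asymp\Inj(M_j)^{-\frac12+\frac{4n^2}{b}} .\qedhere
\]
\end{proof}

\end{document}
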